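\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ber}{\mathbf{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title{Virtually Bernoulli actions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ornstein proved that a transformation with a Bernoulli power is itself Bernoulli. We show that this theorem fails for finitely generated non-abelian free groups, and more generally for all non-elementary hyperbolic groups. Each such group has an action which is not a factor of any Bernoulli shift, although its restriction to every proper subgroup of finite index is Bernoulli. The base entropy can be prescribed. We deduce a complete description of the families of finite index subgroups on which an action can be Bernoulli. In particular, each non-trivial Bernoulli shift over such a free group is virtually measurably conjugate to continuum many pairwise non-conjugate actions of that group.
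\end{abstract}
\maketitle

\section{Introduction}

Bowen's f-invariant entropy \cite{B10} distinguishes Bernoulli shifts over finitely generated free groups. Its discovery raised the question of how much of Ornstein's theory of Bernoulli shifts holds for these groups (see \cite{L17}, \cite{B20}, \cite{S20}). In this paper we study the part of that theory which concerns subgroups of finite index. For a transformation $T$ there are two basic facts. The entropy of $T^k$ is $k$ times the entropy of $T$, and if $T^k$ is Bernoulli then $T$ is Bernoulli. The second fact is Ornstein's root theorem \cite{O74}. Together they show that a Bernoulli shift over $\Z$ is determined, up to measure conjugacy, by its restriction to any non-trivial subgroup.

Seward \cite{S14} extended the first fact to finitely generated free groups $G$. He proved that if $H \leq G$ has finite index and either side of
\begin{equation} \label{EQ SUB}
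f_H(X, \mu) = |G : H| \cdot f_G(X, \mu)
\end{equation}
is defined, then both sides are defined and equal. He used this to classify finite entropy Bernoulli shifts over finitely generated non-amenable virtually free groups up to \emph{virtual measure conjugacy}, that is, up to conjugacy of the restrictions to finite index subgroups. It remains to ask whether an action which is virtually Bernoulli must be Bernoulli. By \eqref{EQ SUB}, f-invariant entropy presents no obstruction.

For $0 < h \leq \infty$ let $\Ber_h$ denote the Bernoulli shift over $G$ whose base has Shannon entropy $h$. When $G$ contains $\Z$ this is well defined up to measure conjugacy \cite{O74}, \cite{St75}. Our main theorem is stated for non-elementary hyperbolic groups. These include all finitely generated non-amenable virtually free groups.

\begin{thm} \label{THM MAIN}
Let $G$ be a non-elementary hyperbolic group and let $0 < h \leq \infty$. There is a probability measure preserving action $G \acts (X, \mu)$ such that
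\begin{enumerate}
\item[\rm (i)] for every proper subgroup $H < G$ of finite index, $H \acts (X, \mu)$ is measurably conjugate to $H \acts \Ber_h$;
\item[\rm (ii)] $G \acts (X, \mu)$ is not a factor of any Bernoulli shift over $G$.
\end{enumerate}
\end{thm}

For free groups the first conclusion extends to many subgroups of infinite index.

\begin{cor} \label{COR FG}
Let $G$ be a finitely generated non-abelian free group and let $0 < h < \infty$. There is an action of $G$ with f-invariant entropy $h$ which is not a factor of a Bernoulli shift, but whose restriction to every proper finitely generated subgroup is Bernoulli.
\end{cor}

The finite index subgroups on which a given action is Bernoulli form a family closed under conjugation and under passing to finite index subgroups. We show that there is no other constraint.

\begin{thm} \label{THM FAMILY}
Let $G$ be a non-elementary hyperbolic group and let $0 < h \leq \infty$. Let $\cH$ be a family of finite index subgroups of $G$ which is closed under conjugation and under passing to finite index subgroups. There is an action $G \acts (X, \mu)$ such that, for each $H \leq G$ of finite index, $H \acts (X, \mu)$ is measurably conjugate to $H \acts \Ber_h$ if $H \in \cH$ and is not a factor of a Bernoulli shift if $H \notin \cH$.
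\end{thm}

It follows that Bernoulli shifts have as many roots as possible.

\begin{cor} \label{COR MANY}
Let $G$ be a finitely generated non-abelian free group, let $H < G$ be a proper subgroup of finite index, and let $0 < h \leq \infty$. Then $H \acts \Ber_h$ extends to continuum many pairwise non-conjugate actions of $G$.
\end{cor}

Bernoullicity can even be destroyed by twisting with a symmetry of order two.

\begin{cor} \label{COR TWIST}
Let $G$ be a finitely generated non-abelian free group and let $0 < h \leq \infty$. There is a measure preserving involution $\theta$ of $\Ber_h$, commuting with $G$, such that for every non-trivial homomorphism $\chi : G \to \Z / 2\Z$ the action $(g, x) \mapsto \theta^{\chi(g)}(g \cdot x)$ is not a factor of a Bernoulli shift.
\end{cor}

The closest earlier results known to us concern other closure properties of Bernoulli shifts. Popa \cite{P06} found non-Bernoulli factors of Bernoulli shifts over groups with property (T). His argument rests on cohomological rigidity, which free groups lack. Bowen showed that inverse limits and $\bar{d}$-limits of Bernoulli shifts need not be Bernoulli (see \cite{B20}). Our example is also a limit of Bernoulli shifts. The difficulty is that the conjugacies to Bernoulli shifts must converge for every proper subgroup of finite index, while no factor map from a Bernoulli shift survives for $G$ itself.

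We briefly describe how this is arranged. We start with an independent random field, compute long parity checks of it, and divide the result into additive shares, one for each coset of $H$. An encoding of the shares is then added to the original field. An $H$-equivariant rule can put all of the dependence on the parity checks into the share of the coset $H$, and this barely affects the encoding. A $G$-equivariant rule has no distinguished coset. We show that on a finite random model the encoding then nearly determines the parity checks, and that this forces the modified field to be very sensitive to noise. Repeating the construction makes the field more sensitive than any factor of a Bernoulli shift can be.

Several ideas are borrowed from other areas. Lemma \ref{LEM PARITY} is an overlap gap argument in the sense of Gamarnik--Sudan \cite{GS17} and Rahman--Vir\'ag \cite{RV17}. Its greedy selection of points along a path follows Wein \cite{W22} and Bresler--Huang \cite{BH21}, and its statement is modeled on correlation intractability \cite{CGH04}. Our shares are mod $p$ analogues of the locally consistent marginals of Sherali--Adams \cite{SA90}. The encoding in Lemma \ref{LEM CODE} is of the type used by Kushilevitz--Ostrovsky--Rabani \cite{KOR00}.

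\subsection*{Organization}
Section \ref{SEC DEFN} contains notation and three standard lemmas. We study parity checks in Section \ref{SEC PARITY} and use them to build sparse graphs in Section \ref{SEC GRAPH}. The shares are introduced in Section \ref{SEC SHARE}. We prove Theorem \ref{THM MAIN} in Section \ref{SEC MAIN} and the remaining results in Section \ref{SEC VIRT}.

\section{Definitions and Notation} \label{SEC DEFN}

Throughout, $G$ is a non-elementary hyperbolic group. It acts on $A^G$ by $(g \cdot x)(v) = x(g^{-1} v)$. A \emph{process} is a random element of $A^G$ with invariant law. A map between such spaces is \emph{local} if there is a finite $E \subseteq G$, called a \emph{window}, such that the output at each $v$ depends only on the input on $v E$. We identify $\F_2^V$ with the set of subsets of $V$, so that addition is symmetric difference. The number of non-zero entries of a vector $x$ is written $|x|$.

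\begin{lem} \label{LEM FREE}
Let $N \lhd G$ have finite index. Then $G$ has a free subgroup with a basis that meets every coset of $N$ in an infinite set.
\end{lem}

\begin{proof}
The boundary of $G$ is perfect, and the pairs $(x^-, x^+)$ of fixed points of infinite order elements are dense in its square \cite{Gr87}. Given $q_1, \ldots, q_m \in G$ we can therefore choose infinite order elements $x_i \in N$ so that the $2m$ points $x_i^-$, $q_i x_i^+$ are distinct. For large $M$ the elements $q_i x_i^M$ freely generate a free group, by the ping-pong lemma. In this way we get a free basis consisting of one element $g_q$ of each coset $q$ and two further elements $x, y \in N$. The elements $g_q$ and $x^i y x^{-i}$, $i \geq 1$, are again a free basis of a subgroup. Now multiply each $x^i y x^{-i}$ by a suitable $g_q$.
\end{proof}

\begin{lem} \label{LEM REL}
Let $a \in \F_2^G$ be an i.i.d.\ process and let $q : \F_2^G \to \{1, 2, \ldots\}$ be continuous. Given $a$, let $Z(g)$, $g \in G$, be independent and uniform on $\{1, \ldots, q(g^{-1} \cdot a)\}$. Then $(a, Z)$ is measurably conjugate, by a map fixing $a$, to the product of $a$ with a Bernoulli shift of base entropy $\EE \log q(a)$.
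\end{lem}

\begin{proof}
We use the following case of Thouvenot's relative isomorphism theorem (\cite{T75}, see also \cite{Ki84}). Let $(Y, Z)$ be a finite valued ergodic process over $\Z$ in which the $Z_j$ are conditionally independent given $Y$, with the conditional law of $Z_j$ depending only on $Y_j$. Then $(Y, Z)$ is conjugate, by a map fixing $Y$, to the product of $Y$ with an i.i.d.\ process of entropy $\mathrm{H}(Z_0 \mid Y_0)$.

Choose $\tau \in G$ of infinite order. Apply this conjugacy on every coset $g \langle \tau \rangle$, with $Y_j = q((g \tau^j)^{-1} \cdot a)$. Given $a$, the outputs on distinct cosets are independent and have the same i.i.d.\ law.
\end{proof}

Every Bernoulli shift is a factor of $[0, 1]^G$. Suppose that a process is given as a factor of $[0, 1]^G$, and fix the factor map. For $0 \leq t \leq 1$, resample each coordinate of the source independently with probability $t$, and denote the resulting output by a superscript $t$. For an $\F_2$-valued component $y$ of the process put
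$$d_y(t) = \PP \big( y(1_G) \neq y^t(1_G) \big).$$
If $y(1_G) = \sum_S y_S$ is the Hoeffding decomposition over the finite sets $S \subseteq G$, then $d_y(t) = 2 \sum_S \|y_S\|_2^2 (1 - (1 - t)^{|S|})$. Hence $d_y$ is non-decreasing, and
\begin{equation} \label{EQ NOISE}
\lim_{t \to 0} d_y(t) = 0, \qquad d_y(t) \geq t \cdot d_y(1).
\end{equation}

Let $F \leq G$ be free with a fixed finite basis. The \emph{finite model} of $F$ is the set $V = \{1, \ldots, n\}$, on which the basis elements act on the right by independent uniformly random permutations. \emph{With high probability} means with probability tending to $1$ as $n \to \infty$, all other parameters being fixed. Each non-identity element of $F$ has $o(n)$ fixed points with high probability \cite{N94}. We will often use the bounded differences inequality \cite{M89}: a function of $n$ independent variables which changes by at most $C$ when one variable is changed deviates from its mean by more than $u$ with probability at most $2 \exp(-2 u^2 / (C^2 n))$.

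\begin{lem} \label{LEM PATH}
Let $x \in A^G$ be a finite valued process given as a factor of $[0, 1]^G$, let $1_G \in E \subseteq F$ be finite, and let $\xi > 0$. On the finite model there is a random path $(x_t)_{0 \leq t \leq 1}$ in $A^V$ with the following properties.
\begin{enumerate}
\item[\rm (i)] The path has finitely many jumps. The number of coordinates changed in a jump is bounded independently of $n$.
\item[\rm (ii)] With high probability, for every $t$ the empirical distribution over $v \in V$ of $(x_0(v g), x_t(v g))_{g \in E}$ is within $\xi$ in total variation of the law of $(x(g), x^t(g))_{g \in E}$.
\item[\rm (iii)] Let $\Psi : A^V \to \R$ be a function determined by the permutations, with Hamming Lipschitz constant bounded independently of $n$. Then with high probability $\max_t \Psi(x_t) - \min_t \Psi(x_t) \leq n^{2/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Approximate $x(1_G)$, with error probability at most $\xi / (4 |E|)$, by a function of finitely many source coordinates. Write these coordinates as $f j$, where $f \in F$ and $j$ lies in a finite set $J$ of representatives of distinct right $F$-cosets. Give each point of $V \times J$ a uniform label, and replace it by a new one at a uniform time in $[0, 1]$, all independently. Define $x_t(v)$ by applying the approximating function to the labels of the points $(v f, j)$ at time $t$. Clause (i) is clear.

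For fixed $t$, the empirical distribution in (ii) converges in probability to the corresponding law for the approximating function. This follows from the bounded differences inequality and the scarcity of fixed points. The convergence is uniform in $t$, since few labels change between consecutive points of a fine grid. This gives (ii). For (iii), condition on the permutations and the times. Each of the $|J| n + 1$ successive labelings is then i.i.d., so the bounded differences inequality and a union bound apply.
\end{proof}

\section{Parity checks} \label{SEC PARITY}

Let $F$ act on the right on a set $V$. A \emph{parity map of length $k$} is a map $P : (\F_2^V)^l \to (\F_2^V)^r$ of the form
$$P(x)^i(v) = \sum_{i' = 1}^l \sum_{j = 1}^k x^{i'}(v \sigma_{i, i', j}),$$
where the $\sigma_{i, i', j}$ are distinct members of the basis of $F$. On the finite model, a rare relation between $x$ and $P(x)$ may well have many solutions. The next lemma says that one cannot travel far through these solutions in small steps.

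\begin{lem} \label{LEM PARITY}
Fix $l, r \geq 1$ and $\gamma, \eta > 0$. The following holds for all sufficiently large $k$. For each $n$, suppose we are given at most $2^n$ maps $\cR$, each assigning to every $x \in (\F_2^V)^l$ a set $\cR(x) \subseteq (\F_2^V)^r$ with
$$|\cR(x)| \leq e^{-\gamma n} \cdot 2^{r n}.$$
Assume that these maps do not depend on the permutations $\sigma_{i, i', j}$. Fix any constant $C$. Then with high probability, every sequence $x_0, \ldots, x_T$ such that $|x_{i+1} + x_i| \leq C$ for all $i$, and such that for some one $\cR$ we have $P(x_i) \in \cR(x_i)$ for all $i$, satisfies $|x_T + x_0| \leq \eta n$.
\end{lem}

\begin{proof}
Choose $K$ with $K \gamma / 2 \geq l + 3$. Choose $0 < \rho < 1/2$ so that $2^{K + l + 2} \rho < \eta$ and so that Hamming balls of radius $2 \rho n$ in $(\F_2^V)^l$ have at most $e^{\gamma n / 2}$ points. Let $U$ be the $l$-dimensional space of those $x$ whose components $x^{i'}$ are all constant.

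Suppose that there is a sequence as in the statement with $|x_T + x_0| > \eta n$. We select terms $z_1, \ldots, z_K$ from it. Having chosen $z_1, \ldots, z_j$ with $0 \leq j < K$, let $U_j$ be the span of $U, x_0, z_1, \ldots, z_j$. Some term of the sequence is at distance greater than $\rho n$ from $U_j$. Otherwise the numbers $|x_i + x_0|$ would lie in $2^{K + l}$ intervals of length $2 \rho n$, and for large $n$ they could not come within $C$ of every point of $[0, \eta n]$. Let $z_{j+1}$ be the first such term. It is within $2 \rho n$ of $U_j$. Thus $(z_1, \ldots, z_K)$ belongs to a deterministic set of at most
\begin{equation} \label{EQ COUNT}
2^{l n} \big( 2^{K + l} e^{\gamma n / 2} \big)^K
\end{equation}
tuples, in each of which every non-empty sum of entries is at distance greater than $\rho n$ from $U$.

Fix one such tuple. We bound the probability that $P(z_j) \in \cR(z_j)$ for all $j$. For each $i'$, regard $(z_1^{i'}, \ldots, z_K^{i'})$ as a word of length $n$ over the alphabet $\F_2^K$. A random permutation of this word has the law of $n$ independent samples from its empirical distribution, conditioned on reproducing that distribution. The conditioning event has probability at least $(n + 1)^{-2^K}$. So at the cost of a factor polynomial in $n$, we may replace all $r l k$ permutations by independent sampling.

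After this replacement the $r n$ vectors $(P(z_1)^i(v), \ldots, P(z_K)^i(v)) \in \F_2^K$ are independent. Each non-empty sum of the $z_j$ has a component whose density lies in $[\rho / l, 1 - \rho / l]$. Therefore the non-trivial Fourier coefficients of the law of each vector are at most $(1 - 2 \rho / l)^k$ in absolute value. If $k$ is large, each vector takes each value with probability at most $2^{-K} (1 + 1/r)$. The probability in question is then at most a polynomial in $n$ times $e^n e^{-K \gamma n}$. Multiplying by \eqref{EQ COUNT} and by the number of maps $\cR$ gives a quantity tending to $0$, by the choice of $K$.
\end{proof}

\section{Sparse graphs} \label{SEC GRAPH}

Fix $0 < \lambda < 1/2$. From now on, whenever $a \in \F_2^G$ is random it is i.i.d.\ with $\PP(a(g) = 1) = \lambda$. In this section and the next we also fix a finite quotient $Q = G / N$, a basis as in Lemma \ref{LEM FREE}, and a basis element $\tau \in N$. A basis element is \emph{new} if it has not yet been used. We let $F$ be generated by finitely many basis elements, including all that are used. Our definitions make sense on any set $V$ with a right action of $F$. We apply them both to $V = G$ and to the finite model.

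We need a graph of bounded degree on a very sparse set of vertices which has no large independent sets on the finite model. This must hold however $a$ is presented as a factor of a Bernoulli shift. We ensure this by building the graph from parity checks of $a$.

Let $0 < \alpha < 1$ and $D = 2^r \geq 2$, and set
$$M = \lceil D / \alpha^2 \rceil, \qquad \Delta = \lceil 8 |Q| / \alpha^3 \rceil.$$
It will be important that $\Delta$ does not depend on $D$. For each $q \in Q$ choose a set $S_q$ of $M$ new basis elements in the coset $q$. Given $u \in (\F_2^V)^r$, call $v$ \emph{marked} if $u^i(v) = 0$ for all $i$. Let $\Lambda$ be the set of marked $v$ such that none of $v \tau, \ldots, v \tau^{D - 1}$ is marked. The \emph{cell} of $v \in \Lambda$ is $\{v \tau^j : 0 \leq j < D\}$. The cells are disjoint and have $D$ points each.

Draw an edge of \emph{color} $q$ from $v$ to $v g$ whenever $g \in S_q$ and $v, v g \in \Lambda$. Then delete all edges which meet a vertex of degree greater than $\Delta$. Call the resulting graph $\Gamma$. Its vertex set is $\Lambda$. Let $\ind(u)$ be the largest size of a subset of $\Lambda$ which, for some $q \in Q$, contains no edge of color $q$. Finally, let $P : \F_2^V \to (\F_2^V)^r$ be a parity map of length $k$ using new basis elements. We regard $\Lambda$ and $\Gamma$ as functions of $a$ by taking $u = P(a)$.

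\begin{lem} \label{LEM GRAPH}
If $k$ is sufficiently large then the following hold.
\begin{enumerate}
\item[\rm (i)] For $V = G$, the marks on each coset $g \langle \tau \rangle$ are i.i.d., and $\PP(g \in \Lambda) \geq 1 / (4 D)$.
\item[\rm (ii)] Suppose that $a$ is a component of the process in Lemma \ref{LEM PATH} and that $\xi < \lambda (1 - \lambda)$. Then with high probability $\ind(P(a_t)) \leq 4 \alpha n / D$ for all $t$.
\end{enumerate}
\end{lem}

\begin{proof}
The bits $P(a)^i(g \tau^j)$ are sums over disjoint sets of coordinates, and their bias tends to $0$ as $k \to \infty$. So $\PP(g \in \Lambda)$ tends to $D^{-1} (1 - 1/D)^{D - 1} > 1 / (3D)$. This proves (i).

For (ii), first let $u$ be uniformly random on the finite model. The set $\Lambda$ has at most $n / D$ points and is independent of the permutations in the sets $S_q$. A given set of size $j = \lceil \alpha n / D \rceil$ is moved off itself by every member of $S_q$ with probability at most $(1 - j / n)^{j M} \leq e^{-n / D}$. Since $\Lambda$ has at most $2^{n / D}$ subsets, with high probability each of its subsets of size $j$ contains edges of all colors before the deletion. With high probability there are at most $|Q| M n / D^2 + o(n)$ edges before the deletion, and hence at most $\alpha n / D$ vertices of degree greater than $\Delta$. Therefore $\ind(u) \leq 2 \alpha n / D$ with high probability.

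Changing one coordinate of $u$ changes boundedly many vertices and edges of $\Gamma$, so $\ind$ is Lipschitz. By the bounded differences inequality there is $\gamma > 0$, independent of $k$, such that with high probability over $\tau$ and the $S_q$ the set
$$\cR = \{u : \ind(u) > 3 \alpha n / D\}$$
has at most $e^{-\gamma n} 2^{r n}$ elements. Take $k$ large enough for Lemma \ref{LEM PARITY} with this $\gamma$ and $\eta = \lambda (1 - \lambda)$. Since $d_a(1) = 2 \lambda (1 - \lambda)$, Lemma \ref{LEM PATH} gives $|a_1 + a_0| > \eta n$ with high probability. So with high probability $P(a_t) \notin \cR$ for some $t$. Now apply clause (iii) of Lemma \ref{LEM PATH} to $\ind \circ P$.
\end{proof}

\section{Sharing a configuration among cosets} \label{SEC SHARE}

Let $N \leq H < G$, let $\Omega = G / H$, and let $p$ be a prime dividing $|\Omega|$. Fix $0 < \delta < 1$ and set $L = \lceil 4 / \delta \rceil$ and $R = 2 L$. For $v \in \Lambda$ let $B_j(v)$ be the ball of radius $j$ about $v$ in $\Gamma$, ignoring the directions of edges. Put $B(v) = B_R(v)$. This set has at most $b = (\Delta + 1)^R$ points. We order them by fixing an enumeration of $F$ and comparing the first elements of $F$ which take $v$ to them.

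Let $\cW$ be the vector space of functions from $\Omega \times 2^{\{1, \ldots, b\}}$ to $\F_p$. It does not depend on $D$. Given $w \in \cW^V$ and $v \in \Lambda$, we use the ordering to view $w_v$ as a function $w_v(\omega, T)$ of $\omega \in \Omega$ and $T \subseteq B(v)$, ignoring any remaining entries. We think of $w_v(\omega, \cdot)$ as an $\F_p$-valued measure on $\F_2^{B(v)}$. Its \emph{marginal} on $I \subseteq B(v)$ is its image under $T \mapsto T \cap I$. We write $[T]$ for the unit mass at $T$.

\begin{defn}
Let $s \in \F_2^V$ and $v \in \Lambda$. We say that $w$ \emph{carries $s$ at $v$} if
\begin{enumerate}
\item[\rm (a)] $\sum_{\omega \in \Omega} w_v(\omega, \cdot) = [s \cap B(v)] - [\varnothing]$;
\item[\rm (b)] for every edge of $\Gamma$ from $v$ to $v g$ and every $\omega \in \Omega$, the measures $w_v(g \omega, \cdot)$ and $w_{v g}(\omega, \cdot)$ have the same marginal on $B(v) \cap B(v g)$.
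\end{enumerate}
\end{defn}

When $\Gamma$ has no large independent sets, an approximate knowledge of $w$ nearly determines $s$.

\begin{lem} \label{LEM RIGID}
Let $V$ be finite. Let $Y$ be the set of $v \in \Lambda$ such that $w$ carries $s$ at $v$, $w'$ carries $s'$ at $v$, $|w_v - w'_v| \leq L$, and $s(v) \neq s'(v)$. Then $|Y| \leq 2 p^{|\Omega|} \cdot \ind(u)$.
\end{lem}

\begin{proof}
Put $\nu = w - w'$. For $v \in Y$ and $v \in I \subseteq B(v)$ define $m(v, I) \in \F_p^\Omega$ by
$$m(v, I)(\omega) = \sum_{T \,:\, T \cap I = s \cap I} \nu_v(\omega, T).$$
By (a) and $s(v) \neq s'(v)$, the coordinates of $m(v, I)$ sum to $1$.

Call $v$ \emph{$j$-steady} if every $T$ which occurs in the support of $\nu_v$ and agrees with $s$ on $B_{j-1}(v)$ also agrees with $s$ on $B_j(v)$. At most $L$ sets $T$ occur, and each violates this condition for at most one $j$. Since $R = 2 L$, there is $1 \leq j \leq R$ for which at least half of the points of $Y$ are $j$-steady. So there are $m \in \F_p^\Omega$ and a set $Y' \subseteq Y$ of $j$-steady points, with $|Y'| \geq |Y| / (2 p^{|\Omega|})$, such that $m(v, B_j(v)) = m$ for all $v \in Y'$. We may assume that $Y'$ is non-empty.

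Suppose that an edge joins two points $v, v g \in Y'$. The set $I = B_j(v) \cap B_j(v g)$ contains both $B_{j-1}(v)$ and $B_{j-1}(v g)$. By steadiness $m(v, I) = m(v g, I) = m$. So (b) gives $m(g \omega) = m(\omega)$ for all $\omega$. On the other hand $m$ is not constant, because its coordinates sum to $1$ and $p$ divides $|\Omega|$. As $Q$ acts transitively on $\Omega$, some $q \in Q$ does not preserve $m$. Then $Y'$ contains no edge of color $q$, and $|Y'| \leq \ind(u)$.
\end{proof}

Next we encode $w$ so that changes of two entries are barely visible, while changes of more than $L$ entries are plainly visible.

\begin{lem} \label{LEM CODE}
For all sufficiently large $D$ there is a map $\phi : \cW \to \F_2^{\{0, \ldots, D - 1\}}$ such that $|\phi(x) + \phi(x')| \leq \delta D$ when $|x - x'| \leq 2$, and $|\phi(x) + \phi(x')| \geq D / 4$ when $|x - x'| > L$.
\end{lem}

\begin{proof}
Choose the $D$ coordinates of $\phi$ independently. For each one, retain every entry of $x$ with probability $\delta / 2$ and apply a uniformly random $\F_2$-valued function to the retained entries. This coordinate separates $x$ from $x'$ with probability $\frac{1}{2} (1 - (1 - \delta / 2)^{|x - x'|})$. This is at most $\delta / 2$ in the first case and at least $2/5$ in the second. Since $\cW$ is finite, the law of large numbers completes the proof.
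\end{proof}

Define $\beta(w) \in \F_2^V$ by $\beta(w)(v \tau^j) = \phi(w_v)(j)$ for $v \in \Lambda$ and $0 \leq j < D$, and by $\beta(w) = 0$ outside of the cells.

For the rest of this section let $V = G$. We describe a supply of configurations $w$ which carry $s$. Let $\mathcal{S}$ be the family of non-empty sets which are contained in some $B(v)$. An \emph{$s$-array} is a function $\zeta : \mathcal{S} \times \Omega \to \F_p$ such that
$$\sum_{\omega \in \Omega} \zeta(S, \omega) = 1_{S \subseteq s} \quad \text{for all } S \in \mathcal{S}.$$
By M\"obius inversion, for each $v \in \Lambda$ there is a unique $w_v$ with
$$\sum_T w_v(\omega, T) = 0, \qquad \sum_{T \supseteq S} w_v(\omega, T) = \zeta(S, v \omega) \quad (\varnothing \neq S \subseteq B(v)).$$
We set all other entries of $w$ equal to $0$. Comparing these sums shows that $w$ carries $s$ at every point of $\Lambda$. The map $\zeta \mapsto w$ is injective and additive. It is $G$-equivariant when $G$ translates both arguments of $\zeta$. We identify $\zeta$ with $w$.

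Each $S \in \mathcal{S}$ has a unique point $o(S)$ for which $o(S)^{-1} S$ comes first in a fixed enumeration of the finite subsets of $F$. Uniqueness holds because $F$ is torsion free. We single out two $s$-arrays:
$$\zeta^G_s(S, \omega) = 1_{S \subseteq s} \cdot 1_{\omega = o(S) H}, \qquad \zeta^H_s(S, \omega) = 1_{S \subseteq s} \cdot 1_{\omega = H}.$$
Both are local functions of $(a, s)$. The first is $G$-equivariant and the second is $H$-equivariant. At $v \in \Lambda$ the second one equals $[s \cap B(v)] - [\varnothing]$ for $\omega = v^{-1} H$ and vanishes for all other $\omega$. So it has at most two non-zero entries at each point, and for every $z \in \cW^G$
\begin{equation} \label{EQ CHEAP}
\beta(z + \zeta_s^H) \text{ and } \beta(z) \text{ differ on at most } \delta D \text{ points of each cell.}
\end{equation}

A \emph{uniform $s$-array} is obtained by choosing the rows $\zeta(S, \cdot)$ independently and uniformly subject to their prescribed sums. Adding either $\zeta_s^G$ or $\zeta_s^H$ to a uniform $\varnothing$-array $z$ produces a uniform $s$-array. Group the rows of $z$ according to the point $v = o(S)$, and index their entries by $(v^{-1} S, v^{-1} \omega)$. Only points $v \in \Lambda$ receive any rows, and the sets $S$ involved lie in $B_{2R}(v)$. So Lemma \ref{LEM REL} shows that $(a, z)$ is conjugate, by a map fixing $a$, to the product of $a$ with a Bernoulli shift of base entropy at most
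\begin{equation} \label{EQ ENT}
D^{-1} \cdot 2^{(\Delta + 1)^{2R}} \cdot |\Omega| \log p.
\end{equation}
This tends to $0$ as $D \to \infty$.

\section{Subgroups and Bernoullicity} \label{SEC MAIN}

We first handle finitely many subgroups by applying the previous section once for each of them, using the output of one application as the input of the next. Let $H_1, \ldots, H_m$ be proper subgroups of finite index. Let $N$ be a finite index normal subgroup contained in all of them, and fix a basis and $\tau$ as in Section \ref{SEC GRAPH}.

A \emph{stage} for $H_1, \ldots, H_m$ consists of a parity map $P : (\F_2^V)^2 \to \F_2^V$ and, for each $i$, a copy of the constructions of Sections \ref{SEC GRAPH} and \ref{SEC SHARE} for $H_i$. The objects in the $i$th copy carry a subscript $i$. All copies use the same $a$ and $\tau$, and all other basis elements are new. Given $a, c \in \F_2^V$ and $W = (w_1, \ldots, w_m)$ with $w_i \in \cW_i^V$, define
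\begin{equation} \label{EQ STAGE}
s_m = P(a, c), \qquad s_{i-1} = \beta_i(w_i) \quad (1 \leq i \leq m), \qquad y = c + (a \cap s_0).
\end{equation}
We call $y$ the \emph{output}. For $V = G$, we call $(a, c, W)$ \emph{admissible} if $c \subseteq a$ and each $w_i$ is an $s_i$-array. This is a closed and $G$-invariant condition. To \emph{run the stage} on $(a, c)$ is to choose $w_m, \ldots, w_1$ in this order, with $w_i$ a uniform $s_i$-array. This random operation is $G$-equivariant.

For an admissible triple, put $z_i = w_i - \zeta^G_{s_i}$ and call $Z = (z_1, \ldots, z_m)$ the \emph{$G$-coordinates} of $W$. The \emph{$H_j$-coordinates} are defined in the same way, except that $z_j = w_j - \zeta^{H_j}_{s_j}$. In either case $Z$ is a local function of $(a, c, W)$ and $W$ is a local function of $(a, c, Z)$. These functions are equivariant for $G$ and for $H_j$, respectively. When the stage is run, in either system of coordinates the $z_i$ are independent uniform $\varnothing$-arrays given $(a, c)$. In particular $Z$ is independent of $c$ given $a$.

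\begin{prop} \label{PROP STAGE}
Let $\epsilon = 10^{-2m - 2} \lambda$. For any $0 < \delta, \eta < 1$ there is a stage for $H_1, \ldots, H_m$ with the following properties.
\begin{enumerate}
\item[\rm (i)] When the stage is run, the process $(a, Z)$ is conjugate, by a map fixing $a$, to the product of $a$ with a Bernoulli shift of base entropy at most $\delta$.
\item[\rm (ii)] For each $j$ there is a $G$-equivariant local map $(a, Z) \mapsto \psi(a, Z) \subseteq a$ such that, under any $H_j$-invariant law on admissible triples and with $Z$ the $H_j$-coordinates,
$$\PP \big( y(g) \neq c(g) + \psi(a, Z)(g) \big) \leq \delta \quad \text{for all } g \in G.$$
\item[\rm (iii)] Let $(a, c, W)$ be an almost surely admissible process which is given as a factor of $G \acts [0, 1]^G$. If $d_y(t) \leq \epsilon$, then $d_a(t) + d_c(t) \leq \eta$.
\end{enumerate}
\end{prop}

\begin{proof}
\underline{Choice of parameters.} Put $\kappa_i = 10^{-2(m - i) - 1}$ for $0 \leq i \leq m$. Set $\Lambda_0 = a$ and $\lambda_0 = \lambda$. We choose the copies in the order $i = 1, \ldots, m$, writing $\lambda_i = 1 / (4 D_i)$. Suppose that the copies before the $i$th have been chosen. For fixed $a$ and $z_1, \ldots, z_{i-1}$, the equations $s_{j-1} = \beta_j(z_j + \zeta^G_{s_j})$, $j < i$, express $s_0$ as a local function of $s_{i-1}$. Let $E_i$ be a non-empty window for this function, valid for all $a, z_1, \ldots, z_{i-1}$. Set
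$$\delta_i = \delta / |E_i|, \qquad \alpha_i = \kappa_i / (100 \, p_i^{|\Omega_i|}).$$
This determines $L_i$ and $\cW_i$.

Call a point $v$ \emph{$i$-poor} if there are $x, x' \in \cW_i$ with $|x - x'| > L_i$ and
$$\big| \{ 0 \leq j < D_i : \phi_i(x)(j) \neq \phi_i(x')(j), \ v \tau^j \in \Lambda_{i-1} \} \big| < \lambda_{i-1} D_i / 8.$$
For $V = G$ the left side has mean at least $\lambda_{i-1} D_i / 4$. Also, the indicator of $\Lambda_{i-1}$ along $v \langle \tau \rangle$ is a function of an i.i.d.\ sequence, with a window not depending on $D_i$. Both facts follow from Lemma \ref{LEM GRAPH}(i) if $i > 1$ and are clear if $i = 1$. By the bounded differences inequality, the probability that $v$ is $i$-poor is exponentially small in $D_i$. Choose $D_i$ so large that Lemma \ref{LEM CODE} applies, that \eqref{EQ ENT} is at most $\delta / m$, and that
\begin{equation} \label{EQ POOR}
\PP(1_G \text{ is $i$-poor}) \leq 0.01 \kappa_i / D_i.
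\end{equation}
Then choose the parity map $P_i$ as in Lemma \ref{LEM GRAPH}. After all $m$ copies are chosen, take the length of $P$ large enough for Lemma \ref{LEM PARITY} with $l = 2$, $r = 1$, $\gamma = \lambda_m / 20$, and $\eta / 2$ in place of $\eta$. Clause (i) now holds.

\underline{Clause (ii).} Put $\hat{s}_{j-1} = \beta_j(z_j)$, put $\hat{s}_{i-1} = \beta_i(z_i + \zeta^G_{\hat{s}_i})$ for $i < j$, and let $\psi(a, Z) = a \cap \hat{s}_0$. By \eqref{EQ CHEAP}, the set $s_{j-1} + \hat{s}_{j-1}$ has upper density at most $\delta_j$ along every coset $g \langle \tau \rangle$. Its law is invariant under $g \tau g^{-1} \in N \leq H_j$, which shifts this coset. So it contains each given point with probability at most $\delta_j$. If it misses $g E_j$, then $s_0(g) = \hat{s}_0(g)$. This proves (ii).

\underline{Clause (iii).} We work on the finite model. Call $a \in \F_2^V$ \emph{regular} if $|\Lambda_m| \geq \lambda_m n / 2$ and if, for each $i$, we have $\ind_i(P_i(a)) \leq 4 \alpha_i n / D_i$ and at most $0.02 \kappa_i n / D_i$ points are $i$-poor. For $\bar{y} \in \F_2^V$ we define a set $\cR_{\bar{y}}(a, c) \subseteq \F_2^V$. It is empty if $a$ is not regular. Otherwise it consists of those $s_m$ for which there are $w_1, \ldots, w_m$ such that, with $s_{i-1} = \beta_i(w_i)$,
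\begin{itemize}
\item each $w_i$ carries $s_i$ at all but $0.02 \kappa_i n / D_i$ points of $\Lambda_i$;
\item $|c + (a \cap s_0) + \bar{y}| \leq 2 \epsilon n$.
\end{itemize}
These $2^n$ maps do not depend on the permutations used by $P$.

We claim that $|\cR_{\bar{y}}(a, c)| \leq e^{-\gamma n} 2^n$. Take two members $s_m, s'_m$, with witnesses $w_i, w'_i$. We show by induction on $i$ that
\begin{equation} \label{EQ IND}
|\Lambda_i \cap (s_i + s'_i)| \leq \kappa_i \lambda_i n.
\end{equation}
For $i = 0$ the left side is at most $4 \epsilon n \leq \kappa_0 \lambda n$. Assume \eqref{EQ IND} for $i - 1$. If $v \in \Lambda_i$ is not $i$-poor and $w_i, w'_i$ differ at $v$ in more than $L_i$ entries, then the cell of $v$ contains at least $\lambda_{i-1} D_i / 8$ points of $\Lambda_{i-1} \cap (s_{i-1} + s'_{i-1})$. So there are at most $8 \kappa_{i-1} n / D_i = 0.08 \kappa_i n / D_i$ such $v$. At most $0.06 \kappa_i n / D_i$ points of $\Lambda_i$ are $i$-poor or are points where one of the two carrying conditions fails. By Lemma \ref{LEM RIGID} and the choice of $\alpha_i$, at most $0.08 \kappa_i n / D_i$ of the remaining points lie in $s_i + s'_i$. The total is $0.22 \kappa_i n / D_i \leq \kappa_i \lambda_i n$, proving \eqref{EQ IND}.

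Taking $i = m$, we see that $s_m$ and $s'_m$ differ on at most one fifth of $\Lambda_m$. By Hoeffding's inequality, the proportion of $\F_2^V$ occupied by $\cR_{\bar{y}}(a, c)$ is at most $\exp(-0.18 |\Lambda_m|) \leq e^{-\gamma n}$. This proves the claim.

Now suppose that $d_y(t) \leq \epsilon$. Apply Lemma \ref{LEM PATH} to $(a, c, W)$, with $E$ large enough for all of the local rules above and with $\xi$ small. We obtain a path $(a_{t'}, c_{t'}, W_{t'})$. Define its outputs $y_{t'}$ by \eqref{EQ STAGE}. If $\xi$ is small enough, then with high probability the following hold for all $t' \leq t$. First, $a_{t'}$ is regular, by Lemma \ref{LEM GRAPH} and \eqref{EQ POOR}. Second, the $i$th carrying condition fails at no more than $0.02 \kappa_i n / D_i$ points, since the process is admissible. Third, $|y_{t'} + y_0| \leq 2 \epsilon n$, since $d_y$ is non-decreasing. Together these say that
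$$P(a_{t'}, c_{t'}) \in \cR_{y_0}(a_{t'}, c_{t'}) \quad \text{for all } t' \leq t.$$
By Lemma \ref{LEM PARITY}, $|a_t + a_0| + |c_t + c_0| \leq \eta n / 2$ with high probability. Hence $d_a(t) + d_c(t) \leq \eta / 2 + 2 \xi$, and this is at most $\eta$ for small $\xi$.
\end{proof}

Notice that $\epsilon$ does not depend on $\delta$ or $\eta$. This is what allows us to stack infinitely many stages.

\begin{proof}[Proof of Theorem \ref{THM MAIN}]
If $G$ has no proper subgroup of finite index then any non-ergodic action will do. Otherwise list these subgroups as $H_1, H_2, \ldots$, allowing repetitions. Choose $\lambda$ so small that
\begin{equation} \label{EQ LAMBDA}
- \lambda \log \lambda - (1 - \lambda) \log (1 - \lambda) + \lambda \log 2 + 2 \lambda < h.
\end{equation}
Put $\epsilon_m = 10^{-2m - 2} \lambda$. Let the $m$th stage be given by Proposition \ref{PROP STAGE} for $H_1, \ldots, H_m$, with $\eta = \epsilon_{m+1}$ and with $\delta = \delta^{(m)}$ chosen below. We denote its variables by $(a, c_m, W_m)$, its coordinates by $Z_m$, and its output by $c_{m-1}$.

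Once $m$ stages are chosen, each of $c_0, \ldots, c_m$ is a local function of $a$, $c_m$, and $Z_1, \ldots, Z_m$. Let $r_m \geq 1$ bound the sizes of the windows, for all of the finitely many choices of coordinate systems. We take $\delta^{(1)} = \lambda$ and
$$\delta^{(m+1)} = \min \big( \delta^{(m)} / 2, \ 1 / (m r_m) \big).$$

For $M \geq 1$, let $c_M$ be a uniformly random subset of $a$, and run the stages $M, M - 1, \ldots, 1$ in turn. Set the variables of index greater than $M$ equal to $0$. This defines a $G$-invariant measure $\mu_M$ on the compact space $X$ of all sequences $(a, c_0, c_1, \ldots, W_1, W_2, \ldots)$. Let $\mu$ be a weak$^*$ limit point of the $\mu_M$. Then $\mu$ is $G$-invariant. Almost surely each $(a, c_m, W_m)$ is admissible with output $c_{m-1}$, since these are closed conditions.

Suppose that $G \acts (X, \mu)$ is a factor of $[0, 1]^G$. By \eqref{EQ NOISE} there is $t > 0$ with $d_{c_0}(t) \leq \epsilon_1$. Clause (iii) of Proposition \ref{PROP STAGE} and induction give $d_a(t) + d_{c_m}(t) \leq \epsilon_{m+1}$ for every $m \geq 1$. So $d_a(t) = 0$. But \eqref{EQ NOISE} gives $d_a(t) \geq 2 t \lambda (1 - \lambda)$. Thus $G \acts (X, \mu)$ is not a factor of a Bernoulli shift.

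Now fix $H = H_j$. Let $Z_m$ be the $G$-coordinates for $m < j$ and the $H_j$-coordinates for $m \geq j$. For $m \geq j$ let $\psi_m = \psi_m(a, Z_m)$ be given by clause (ii) of Proposition \ref{PROP STAGE}, and put
$$b_m = c_m + \psi_j + \cdots + \psi_m.$$
Each $Z_m$ and each $b_m$ is a continuous $H$-equivariant function on $X$. For $m > j$ we have $b_m + b_{m-1} = c_{m-1} + c_m + \psi_m$, and so
\begin{equation} \label{EQ CAUCHY}
\PP \big( b_m(g) \neq b_{m-1}(g) \big) \leq \delta^{(m)} \quad \text{for all } g \in G.
\end{equation}
This holds under $\mu$, and under $\mu_M$ for $M \geq m$. Hence $b_m$ converges pointwise, $\mu$-almost surely, to some $b \subseteq a$. Consider the $H$-equivariant map
$$\Theta = (a, b, Z_1, Z_2, \ldots).$$

Let $\nu$ be the law under which, given $a$, the variables $b, Z_1, Z_2, \ldots$ are independent, $b$ is a uniformly random subset of $a$, and each $Z_m$ consists of independent uniform $\varnothing$-arrays. By clause (i) of Proposition \ref{PROP STAGE}, $\nu$ is a $G$-invariant measure conjugate to $\Ber_{h'}$ for some $h' > 0$. The number $h'$ does not depend on $H$, and $h' < h$ by \eqref{EQ LAMBDA}.

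We check that $\Theta_* \mu = \nu$. Under $\mu_M$ the variables $c_M, Z_1, \ldots, Z_M$ are independent given $a$. The set $b_M$ is obtained from the uniformly random set $c_M \subseteq a$ by adding a subset of $a$ determined by $a, Z_1, \ldots, Z_M$. So under $\mu_M$ the law of $(a, b_M, Z_1, \ldots, Z_M)$ is the corresponding marginal of $\nu$. Fix a cylinder event involving $k$ coordinates of $b$. By \eqref{EQ CAUCHY}, for all large $M$ the $\mu_M$-probability that $(a, b_m, Z_1, Z_2, \ldots)$ belongs to this event is within $2 k \delta^{(m+1)}$ of its $\nu$-measure. Letting $M \to \infty$ along the chosen subsequence and then $m \to \infty$ gives $\Theta_* \mu = \nu$.

It remains to see that $\Theta$ is injective on a conull set. Fix $i$ and $g$. For large $m$, the set $b + \psi_j + \cdots + \psi_m$ is a function of $\Theta$. By \eqref{EQ CAUCHY}, it differs from $c_m$ at any given point with probability at most $2 \delta^{(m+1)}$. Substitute it for $c_m$ in the local formula for $c_i(g)$. The result is a function of $\Theta$ which equals $c_i(g)$ outside a set of measure at most $2 r_m \delta^{(m+1)} \leq 2 / m$. Therefore every $c_i$ is almost surely a function of $\Theta$. So is every $W_i$, being determined by $(a, c_i, Z_i)$.

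Thus $H \acts (X, \mu)$ is conjugate to $H \acts \Ber_{h'}$ for every proper $H$ of finite index. The product of $(X, \mu)$ with $\Ber_{h - h'}$ has both of the required properties.
\end{proof}

\section{Virtual measure conjugacy} \label{SEC VIRT}

\begin{proof}[Proof of Corollary \ref{COR FG}]
Take the action from Theorem \ref{THM MAIN}. By M.~Hall's theorem \cite{H49}, every proper finitely generated subgroup of $G$ lies in a proper subgroup of finite index. So it acts as it does on $\Ber_h$. Applying \eqref{EQ SUB} to both $X$ and $\Ber_h$, with any proper $H$ of finite index, gives $f_G(X, \mu) = f_G(\Ber_h)$. The latter equals $h$ by \cite{B10}.
\end{proof}

For an action $K \acts (Y, \nu)$ of a subgroup $K \leq G$, the \emph{coinduced action} is the action of $G$ by left translation on
$$\{x : G \to Y \mid x(g k) = k^{-1} \cdot x(g) \text{ for all } g \in G, \ k \in K\}.$$
Here the values of $x$ on distinct left $K$-cosets are independent with law $\nu$. Coinduction takes a Bernoulli shift over $K$ to the Bernoulli shift over $G$ with the same base.

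\begin{proof}[Proof of Theorem \ref{THM FAMILY}]
If $G \in \cH$ then we take $\Ber_h$. Otherwise choose numbers $h_K > 0$ with sum $h$, indexed by the countably many finite index subgroups $K \notin \cH$. Each such $K$ is non-elementary hyperbolic. Let $K \acts Y_K$ be given by Theorem \ref{THM MAIN} with base entropy $h_K$, let $X_K$ be the coinduced action of $G$, and let $X = \prod_K X_K$.

If $K \notin \cH$, then evaluation at $1_G$ makes $Y_K$ a factor of $K \acts X$. So $K \acts X$ is not a factor of a Bernoulli shift.

Now let $H \in \cH$. The action $H \acts X_K$ is a product over the double cosets $H g K$. The term for $H g K$ is coinduced to $H$ from $H \cap g K g^{-1}$, which acts on $Y_K$ through $g^{-1} H g \cap K$. This last group is a proper finite index subgroup of $K$, since otherwise $K \leq g^{-1} H g$ would belong to $\cH$. So each term is unchanged, up to conjugacy, if $Y_K$ is replaced by the Bernoulli shift over $K$ with base entropy $h_K$. Hence $H \acts X_K$ is conjugate to $H \acts \Ber_{h_K}$. Taking the product over $K$ completes the proof.
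\end{proof}

\begin{proof}[Proof of Corollary \ref{COR MANY}]
For each prime $\ell > |G : H|$ choose $N_\ell \lhd G$ of index $\ell$. Given a set $\Pi$ of such primes, let $\cH_\Pi$ consist of the finite index subgroups contained in a conjugate of $H$ or in some $N_\ell$ with $\ell \in \Pi$. Since $N_\ell$ is maximal, $N_\ell \in \cH_\Pi$ if and only if $\ell \in \Pi$. So the actions given by Theorem \ref{THM FAMILY} for the families $\cH_\Pi$ are pairwise non-conjugate. Each restricts on $H$ to a copy of $H \acts \Ber_h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR TWIST}]
Apply Theorem \ref{THM FAMILY} to the virtually free group $G \times \Z / 2\Z$, with base entropy $h / 2$ and with $\cH$ the family of finite index subgroups of $G \times \{0\}$. The restriction to $G \times \{0\}$ is conjugate to $G \acts \Ber_h$, and the second factor supplies $\theta$. The twisted action is the restriction to the graph of $\chi$. This subgroup has index two and does not belong to $\cH$.
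\end{proof}

Our examples require infinitely many stages, and our use of random permutations requires free subgroups. We do not know if either is necessary.

\begin{prob}
If a finite state Markov process over a finitely generated free group is virtually Bernoulli, must it be Bernoulli?
\end{prob}

\begin{prob}
Does Theorem \ref{THM MAIN} hold for every finitely generated non-amenable group?
\end{prob}

\end{document}
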